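\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\Om}{\Omega}
\newcommand{\LN}{\Lambda_N}
\newcommand{\LD}{\Lambda_D}
\newcommand{\E}{\mathcal E}
\newcommand{\ep}{\varepsilon}
\newcommand{\sgn}{\operatorname{sgn}}

\title{Critical SQG with an insulating wall}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study critical SQG in a smooth bounded planar domain with an impermeable wall, when the dissipation is the square root of the Neumann Laplacian. Every Lipschitz datum generates a unique global solution, which is $C^{1,\gamma}$ up to the boundary at positive times. The velocity diverges logarithmically at the wall, and the solution obeys $\pa_n\theta=\theta\,\pa_\tau\theta$ in place of the Neumann condition.
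\end{abstract}

\maketitle

\section{Introduction}

The surface quasigeostrophic equation (SQG) describes the transport of temperature on the boundary of a rapidly rotating stratified fluid (\cite{held}, \cite{cmt}). With dissipation $\sqrt{-\Delta}$, its scaling preserves the $L^\infty$ norm, which is the strongest quantity controlled for free. In the absence of walls, large solutions of this critical equation are globally regular (\cite{caf}, \cite{knv}). Later proofs use duality (\cite{kn}) or nonlinear lower bounds for the dissipation (\cite{cv}, \cite{ctv}).

In bounded domains the theory has been developed for the square root $\LD$ of the Dirichlet Laplacian. Constantin and Ignatova obtained interior H\"older and Lipschitz bounds (\cite{ci}), and then estimates near the boundary (\cite{ci2}). Stokols and Vasseur proved H\"older continuity up to the boundary (\cite{sv}). Global regularity is due to Constantin, Ignatova and Nguyen (\cite{cin}); see also \cite{al} for the forced equation. In all these works the temperature vanishes on the wall. A different model of a coast was studied by Kriventsov (\cite{kri}).

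Here the wall is insulating. Let $\Om\subset\mathbb R^2$ be a bounded connected open set with $C^\infty$ boundary, and let $\LN$ be the square root of the Neumann Laplacian. The equation is
\begin{equation}\label{sqg}
\pa_t\theta+u\cdot\na\theta+\LN\theta=0,\qquad u=R_D^\perp\theta=\na^\perp\LD^{-1}\theta,
\end{equation}
with $\na^\perp=(-\pa_2,\pa_1)$. The stream function vanishes on $\pa\Om$, so no fluid crosses the wall, and the total heat $\int_\Om\theta$ is conserved.

Two features separate \eqref{sqg} from the Dirichlet problem. Since $\LN1=0$, the dissipation provides no damping at the wall. Since $\theta$ does not vanish there, the velocity is unbounded, however smooth $\theta$ may be, and its shear is of critical size at every small scale. For a flat wall, reflection and \cite{caf} give H\"older continuity of suitably constructed weak solutions. We know of no earlier well-posedness result for \eqref{sqg} with data that are nonzero on the wall, even for short time.

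We write $Q_T=\Om\times(0,T)$ and $C^\alpha=C^\alpha(\overline\Om)$. A \emph{strong solution} is a function which belongs to $W^{1,3}(Q_T)$ for all $T$ and satisfies \eqref{sqg} almost everywhere. Our first result is global well-posedness, with no smallness or compatibility condition.

\begin{thm}\label{main}
Let $\theta_0\in W^{1,\infty}(\Om)$. There is a unique strong solution of \eqref{sqg} with initial datum $\theta_0$. It belongs to $W^{1,p}(Q_T)$ for all $p,T<\infty$. There are $\alpha>0$ and $\Gamma$, depending only on $\Om$ and $\|\theta_0\|_{L^\infty}$, such that
\begin{equation}\label{unif}
\|\theta(t)\|_{L^\infty}\le\|\theta_0\|_{L^\infty},\qquad
\|\theta(t)\|_{C^\alpha}\le\Gamma\|\theta_0\|_{C^\alpha}\qquad\text{for all }t\ge0 .
\end{equation}
\end{thm}

The second result describes the solution at the wall. Let $d(x)=\operatorname{dist}(x,\pa\Om)$. Near $\pa\Om$ set $n=-\na d$ and $\tau=-\na^\perp d$, so that $n$ is the outer unit normal and $\tau$ is the positively oriented unit tangent.

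\begin{thm}\label{wall}
There is $\gamma>0$, depending only on $\Om$ and $\|\theta_0\|_{L^\infty}$, such that for $0<t_0<T$ the solution of Theorem \ref{main} satisfies
\[
\sup_{t_0\le t\le T}\|\theta(t)\|_{C^{1,\gamma}(\overline\Om)}<\infty,\qquad \pa_t\theta\in L^\infty(t_0,T;C^\gamma).
\]
For every $t>0$,
\begin{equation}\label{bc}
\pa_n\theta=\theta\,\pa_\tau\theta\qquad\text{on }\pa\Om,
\end{equation}
and $u+\frac2\pi\,\theta\log(1/d)\,\tau$ is H\"older continuous up to the boundary in a neighborhood of $\pa\Om$.
\end{thm}

\begin{rem}
By \eqref{bc}, $\theta(t)$ satisfies the Neumann condition only if it is constant on each component of $\pa\Om$. If $\theta_0$ is not of this kind, then for small $t>0$ the solution lies outside $\mathcal D(\LN^s)$ for every $s>\frac32$. This happens even when $\theta_0$ is a Neumann eigenfunction. Thus there can be no local theory in $\mathcal D(\LN^2)$, in contrast with the Dirichlet case (\cite{ci}). We do not determine the best $\gamma$, and our gradient bounds depend on $T$.
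\end{rem}

The proofs have four ingredients. The first is a H\"older estimate for the linear equation with drift $R_D^\perp\varphi$, where $\varphi$ is only bounded. We adapt the duality method of Kiselev and Nazarov (\cite{kn}), moving the test function along a regularized flow which stays in $\overline\Om$.

The second is a nonlinear lower bound for $f=Z\theta$, where $Z$ is a divergence-free vector field tangent to the wall:
\[
\int_\Om|f|^{p-2}f\,\LN f\ge c\,[\theta]_\alpha^{-\frac1{1-\alpha}}\int_\Om|f|^{p+\frac1{1-\alpha}} .
\]
Bounds of this type originate in \cite{cv}, and their derivation from the heat kernel follows Constantin and Ignatova (\cite{ci}). For tangent fields they need no cutoff and do not degenerate at the boundary.

The third ingredient is that the flow of $Z$ commutes with $\LN$ and $\LD$ up to an error of order one. The singular part of the velocity is tangential, so the only drift acting on the normal derivative is small near the wall. Maximal regularity then recovers the whole gradient. Tangent fields are a familiar tool in boundary layer theory (see \cite{mr}).

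The fourth is an expansion at the wall. Both $u\cdot\na\theta$ and $\LN\theta$ contain a multiple of $\log d$, and \eqref{bc} is the condition for these to cancel.

After the preliminaries we treat, in order, the lower bound, the Riesz transforms and the commutators. We then prove the H\"older bounds, the gradient bounds and Theorem \ref{wall}, and illustrate \eqref{bc} in a half space. Two appendices contain the boundary expansions and the construction of approximate solutions.

\section{Preliminaries}

Constants $c,C$ depend on $\Om$ and on the exponents involved, unless more is indicated. We write $\|\cdot\|_p$ for the norm of $L^p(\Om)$, $[\cdot]_\alpha$ for the H\"older seminorm on $\overline\Om$, and $\bar f$ for the mean of $f$.

Let $H_D$ and $H_N$ be the Dirichlet and Neumann heat kernels. They are symmetric, and $\int_\Om H_N(t,x,y)\,dy=1$. For $B\in\{D,N\}$, $k\in\{1,2\}$, $x,y\in\overline\Om$ and $t>0$,
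\begin{equation}\label{heat}
|\na_x^kH_B(t,x,y)|\le Ct^{-1-\frac k2}e^{-\frac{|x-y|^2}{Ct}},\qquad
H_N(t,x,y)\ge ct^{-1}e^{-\frac{|x-y|^2}{ct}} .
\end{equation}
For $t\le1$ see \cite{ei} and \cite{ck}; for $t\ge1$ these bounds follow from the spectral gap. The spectral theorem gives
\begin{equation}\label{sub}
\LD^{-1}f=\frac1{\sqrt\pi}\int_0^\infty t^{-\frac12}e^{t\Delta_D}f\,dt,\qquad
\LN f=\frac1{2\sqrt\pi}\int_0^\infty t^{-\frac32}\big(f-e^{t\Delta_N}f\big)\,dt .
\end{equation}
Consequently, for $f,g\in H^1(\Om)$,
\[
\int_\Om g\,\LN f=\E(f,g):=\frac12\iint_{\Om\times\Om}K(x,y)(f(x)-f(y))(g(x)-g(y))\,dx\,dy,
\]
where
\begin{equation}\label{K}
K(x,y)=\frac1{2\sqrt\pi}\int_0^\infty t^{-\frac32}H_N(t,x,y)\,dt\ge\frac c{|x-y|^3}.
\end{equation}
The embedding $H^{1/2}(\Om)\subset L^4(\Om)$ therefore yields
\begin{equation}\label{sob}
\|f-\bar f\|_4^2\le C\E(f,f).
\end{equation}

We use three known results.

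\smallskip
\noindent\textbf{(A)} (\cite{see}) For $1<p<\infty$, the domains of $\LD$ and $\LN$ in $L^p$ are $W^{1,p}_0(\Om)$ and $W^{1,p}(\Om)$. On these domains $\|\Lambda_Bf\|_p$ is comparable to $\|\na f\|_p$. In particular $R_D^\perp$ and $R_Nf:=\na\LN^{-1}(f-\bar f)$ are bounded in $L^p$.

\smallskip
\noindent\textbf{(B)} (\cite{lam}) The generator of a symmetric Markov semigroup has maximal $L^p$ regularity, $1<p<\infty$. In view of (A), the problem $\pa_tf+\LN f=F$, $f(0)=f_0$, has a unique solution with
\[
\|f\|_{W^{1,p}(Q_T)}\le C_{p,T}\big(\|F\|_{L^p(Q_T)}+\|f_0\|_{W^{1,p}(\Om)}\big).
\]

\noindent\textbf{(C)} (\cite{at}, with the Gaussian bounds of \cite{atg}) There is $\eta\in(0,\frac12]$ with the following property. Let $A(x)$ be a complex matrix with $\|A-I\|_\infty\le\eta$, and let $L=-\operatorname{div}A\na$ have form domain $V=H_0^1(\Om)$ or $V=H^1(\Om)$. Then $\|L^{1/2}f\|_p\le C_p\|f\|_{W^{1,p}}$ for $2\le p<\infty$ and $f\in V\cap W^{1,p}$, uniformly in $A$.

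\smallskip
For $\ep\ge0$ we put
\[
J_\ep=(1+\ep\LD)^{-3},\qquad S_\ep=\LD^{-1}J_\ep .
\]
The resolvent $(1+\ep\LD)^{-1}$ is a contraction in $L^p$ for $1\le p\le\infty$. If $p<\infty$, it tends strongly to the identity as $\ep\to0$. For $\ep>0$, $S_\ep$ maps $L^2$ into $H^4\cap H_0^1\subset C^2(\overline\Om)$.

Fix $\rho\in C^\infty(\overline\Om)$, positive in $\Om$ and equal to $d$ near $\pa\Om$. The vector fields
\[
Z_0=\na^\perp\rho,\qquad Z_1=\na^\perp(x_1\rho),\qquad Z_2=\na^\perp(x_2\rho)
\]
are divergence-free and tangent to $\pa\Om$. We identify them with derivations, so that
\begin{equation}\label{span}
\rho\,\pa_1=x_2Z_0-Z_2,\qquad \rho\,\pa_2=Z_1-x_1Z_0 .
\end{equation}
The letter $Z$ stands for any of the three. Its flow $\Phi_h$ consists of area preserving diffeomorphisms of $\overline\Om$. We set
\[
U_hf=f\circ\Phi_h,\qquad \delta_hf=\frac{U_hf-f}h=Z\Big(\frac1h\int_0^hU_\sigma f\,d\sigma\Big).
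\]
Note that $\|\delta_hf\|_p\le\|Zf\|_p$.

The next lemma reduces H\"older estimates to estimates for smooth functions.

\begin{lemma}\label{interp}
Let $P$ be linear, with $\|Pf\|_p\le C_p\|f\|_\infty$ for all $p<\infty$ and $\|Pf\|_{C^\sigma}\le C\|f\|_{C^3}$ for some $\sigma\in(0,1)$. For each $\beta\in(0,1)$ there is $\gamma=\gamma(\beta,\sigma)>0$ such that $\|Pf\|_{C^\gamma}\le C\|f\|_{C^\beta}$. Moreover, each $f\in C^\beta$ is the uniform limit of smooth functions $f_k$ for which $Pf_k\to Pf$ uniformly.
\end{lemma}

\begin{proof}
Let $\|f\|_{C^\beta}=1$. Extend $f$ to the plane and mollify at scale $2^{-k}$ to obtain $f_k$. The differences $g_k=f_{k+1}-f_k$ satisfy $\|g_k\|_\infty\le C2^{-k\beta}$ and $\|g_k\|_{C^3}\le C2^{3k}$. By the Gagliardo--Nirenberg inequality,
\[
\|Pg_k\|_{C^\gamma}\le C\|Pg_k\|_p^{1-\kappa}\|Pg_k\|_{C^\sigma}^\kappa\le C2^{k(3\kappa-\beta(1-\kappa))},\qquad \kappa=\frac{\gamma+2/p}{\sigma+2/p}.
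\]
For small $\gamma$ and large $p$ this is summable in $k$.
\end{proof}

\section{Nonlinear Lower Bounds}

Define $D(f)(x)=\int_\Om K(x,y)(f(x)-f(y))^2\,dy$.

\begin{prop}\label{lower}
Let $0<\alpha<1$, let $\vartheta\in H^1\cap C^\alpha$ with $[\vartheta]_\alpha\le A$, and let $f=Z\vartheta$. Then, almost everywhere in $\Om$,
\begin{equation}\label{low1}
D(f)\ge cA^{-\frac1{1-\alpha}}|f|^{2+\frac1{1-\alpha}} .
\end{equation}
If also $f\in H^1\cap L^\infty$ and $p\ge2$, then
\begin{equation}\label{low2}
\int_\Om|f|^{p-2}f\,\LN f\ge cA^{-\frac1{1-\alpha}}\int_\Om|f|^{p+\frac1{1-\alpha}} .
\end{equation}
\end{prop}

\begin{proof}
The field $Z$ is divergence-free and tangent, so integration by parts produces no boundary term. By \eqref{heat},
\[
|e^{t\Delta_N}f(x)|=\Big|\int_\Om Z(y)\cdot\na_yH_N(t,x,y)\,(\vartheta(y)-\vartheta(x))\,dy\Big|\le C_1At^{\frac{\alpha-1}2}.
\]
Suppose $f(x)\ne0$, and define $s$ by $C_1As^{\frac{\alpha-1}2}=\frac12|f(x)|$. From \eqref{K} and Jensen's inequality,
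\[
D(f)(x)\ge\frac1{2\sqrt\pi}\int_s^\infty t^{-\frac32}\big(f(x)-e^{t\Delta_N}f(x)\big)^2dt\ge cs^{-\frac12}f(x)^2 .
\]
This is \eqref{low1}. The elementary inequality
\[
(a-b)(|a|^{p-2}a-|b|^{p-2}b)\ge\tfrac12(|a|^{p-2}+|b|^{p-2})(a-b)^2
\]
gives $\E(f,|f|^{p-2}f)\ge\frac12\int|f|^{p-2}D(f)$, and \eqref{low2} follows.
\end{proof}

\section{Bounds for Riesz transforms}

For $b=R_D^\perp\varphi$ and $r>0$, the part of $b$ at scales above $r$ is
\begin{equation}\label{br}
b_r=\frac1{\sqrt\pi}\int_{r^2}^\infty t^{-\frac12}\na^\perp e^{t\Delta_D}\varphi\,dt .
\end{equation}
It is tangent to $\pa\Om$, because $e^{t\Delta_D}\varphi$ vanishes there.

\begin{lemma}\label{bmo}
If $\|\varphi\|_\infty\le M$, then $\|\na b_r\|_\infty\le CM/r$. For $x_0\in\overline\Om$ and integers $k\ge0$,
\[
\|b-b_r(x_0)\|_{L^6(\Om\cap B(x_0,2^kr))}\le CM(1+k)(2^kr)^{\frac13}.
\]
\end{lemma}

\begin{proof}
From \eqref{heat} we get $\|\na b_r\|_\infty\le CM/r$ and $\|b_r-b_{2r}\|_\infty\le CM$. It is therefore enough to bound $b-b_r$ by $CMr^{1/3}$ in $L^6(\Om\cap B(x_0,r))$, and to apply this bound with $2^kr$ in place of $r$.

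By linearity we may treat two cases separately. If $\varphi$ is supported in $B(x_0,2r)$, then $\|b\|_6\le CMr^{1/3}$ by (A), and $|b_r|\le CMr^2\int_{r^2}^\infty t^{-2}dt\le CM$. If $\varphi$ vanishes in $B(x_0,2r)$, then in $B(x_0,r)$ we have $|b-b_r|\le CM\int_0^{r^2}t^{-1}e^{-r^2/(Ct)}dt\le CM$.
\end{proof}

For H\"older continuous functions the singularity at the wall can be computed.

\begin{prop}\label{layer}
For each $\beta\in(0,1)$ there is $\gamma>0$ such that the three vector fields
\[
R_D^\perp\varphi-\tfrac2\pi\,\varphi\log(1/\rho)\,Z_0,\qquad R_N\varphi,\qquad R_N\big(\varphi\log(1/\rho)\big)
\]
have $C^\gamma$ norms at most $C\|\varphi\|_{C^\beta}$. On $\pa\Om$,
\begin{equation}\label{traces}
\na\rho\cdot R_N\varphi=0,\qquad \na\rho\cdot R_N\big(\varphi\log(1/\rho)\big)=-\tfrac\pi2\,\varphi .
\end{equation}
\end{prop}

\begin{proof}
By (A), all three operators map $L^\infty$ into every $L^p$, $p<\infty$. By Lemma \ref{interp} it suffices to bound them from $C^3$ into some H\"older space, and to verify \eqref{traces} for smooth $\varphi$. In Appendix 1 we show that, with $\tilde\varphi=\varphi-\rho\,\na\rho\cdot\na\varphi$,
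\begin{align}
\na\LD^{-1}\varphi&=\tfrac2\pi\,\varphi\log(1/\rho)\,\na\rho+g_1,\label{expD}\\
\LN(\rho\tilde\varphi)&=-\tfrac2\pi\,\varphi\log(1/\rho)+g_2,\label{expN}
\end{align}
where $\|g_i\|_{C^{1/2}}\le C\|\varphi\|_{C^3}$. The first identity settles the first operator.

If $\varphi\in W^{1,4}$, then by (A) the function $\LN^{-1}(\varphi-\bar\varphi)$ is in the $L^4$ domain of the Neumann Laplacian. So $R_N\varphi\in W^{1,4}\subset C^{1/2}$, with zero normal component. This settles the second operator, for every $\beta$.

Finally, \eqref{expN} gives $R_N(\varphi\log(1/\rho))=\frac\pi2\big(R_Ng_2-\na(\rho\tilde\varphi)\big)$. We apply to $g_2$ what was just proved, and note that $\na\rho\cdot\na(\rho\tilde\varphi)=\varphi$ on $\pa\Om$.
\end{proof}

\section{Commutators}

The following bound rests on the analytic dependence of a square root on the coefficients, a classical device in the study of Kato's problem.

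\begin{lemma}\label{comm}
There is $h_0\in(0,1]$ such that for $|h|\le h_0$ and $2\le p<\infty$,
\[
\|[U_h,\Lambda_B]f\|_p\le C|h|\,\|f\|_{W^{1,p}} .
\]
Here $f\in W^{1,p}$ if $B=N$, and $f\in W_0^{1,p}$ if $B=D$.
\end{lemma}

\begin{proof}
The operator $U_h$ is unitary in $L^2$ and preserves $H^1$ and $H_0^1$. Changing variables in the Dirichlet integral, we find that $U_h(-\Delta_B)U_h^{-1}=-\operatorname{div}A_h\na$, with the same form domain and with $\|A_h-I\|_\infty\le C_0|h|$ for $|h|\le1$. Let $h_0=\min\{1,\eta/(2C_0)\}$. For complex $|z|<1$ define
\[
A(z)=I+z\,\frac{\eta\,(A_h-I)}{C_0|h|},\qquad L(z)=-\operatorname{div}A(z)\na .
\]
Then $L(0)^{1/2}=\Lambda_B$, and $L(z_h)^{1/2}=U_h\Lambda_BU_h^{-1}$ at $z_h=C_0|h|/\eta$. For $g\in C_0^\infty(\Om)$ consider
\[
G(z)=\int_\Om g\,L(z)^{\frac12}U_hf=\frac2\pi\int_0^\infty\!\!\int_\Om A(z)\na(1+t^2L(z))^{-1}U_hf\cdot\na g\,dx\,dt .
\]
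By the Lax--Milgram lemma the inner integral is holomorphic in $z$, and it is $O(\min\{1,t^{-2}\})$ uniformly in $z$. Hence $G$ is holomorphic. By (C), $|G|\le C\|f\|_{W^{1,p}}\|g\|_{p'}$. The Schwarz lemma bounds $G(z_h)-G(0)=\int g\,[U_h,\Lambda_B]f$ by $C|h|\|f\|_{W^{1,p}}\|g\|_{p'}$.
\end{proof}

\begin{lemma}\label{stream}
Let $\ep\ge0$ and $\psi=S_\ep\theta$. For $0<|h|\le h_0$ and $2\le p<\infty$,
\begin{equation}\label{zpsi}
\|\delta_h\psi\|_{W_0^{1,p}}+\|Z\psi\|_{W_0^{1,p}}\le C\|\theta\|_{W^{1,p}} .
\end{equation}
For each $\alpha\in(0,1)$ there is $\gamma>0$ such that
\begin{equation}\label{normal}
|Z_0\psi|\le C\|\theta\|_{C^\alpha}\,d^{\,\gamma}\quad\text{in }\Om .
\end{equation}
The constants do not depend on $\ep$ or $h$.
\end{lemma}

\begin{proof}
With $G=(1+\ep\LD)^{-1}$ we have
\[
[U_h,\LD^{-1}]=-\LD^{-1}[U_h,\LD]\LD^{-1},\qquad [U_h,G]=-G[U_h,\LD]\,\ep G .
\]
By (A), both $\LD^{-1}$ and $\ep G=\LD^{-1}(1-G)$ are bounded from $L^p$ to $W_0^{1,p}$, uniformly in $\ep$. Lemma \ref{comm} shows that $[U_h,S_\ep]$ has norm at most $C|h|$ from $L^p$ to $W_0^{1,p}$. Since $\delta_h\psi=S_\ep\delta_h\theta+h^{-1}[U_h,S_\ep]\theta$, we obtain the bound on $\delta_h\psi$. The bound on $Z\psi$ follows as $h\to0$.

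Thus $Z_0S_\ep$ maps $W^{1,4}$ into $W_0^{1,4}\subset C^{1/2}$. By (A) it is bounded in every $L^p$, $1<p<\infty$. Lemma \ref{interp} shows that $Z_0\psi$ is bounded in $C^\gamma$ and vanishes on $\pa\Om$.
\end{proof}

\section{SQG: H\"older bounds}

In this section $b=R_D^\perp\varphi$, where $\varphi$ is measurable on $Q_T$ and $|\varphi|\le M$. We call $b$ \emph{regular} if it belongs to $L^\infty(0,T;C^1(\overline\Om))$.

\begin{prop}\label{holder}
There are $\alpha\in(0,\frac14]$ and $\Gamma$, depending only on $\Om$ and $M$, with the following property. Suppose
\[
\pa_tf+b\cdot\na f+\LN f=F\quad\text{in }Q_T,
\]
where either $b$ is regular and $f\in H^1(Q_T)$, or $f\in W^{1,12}(Q_T)$. Then for $0\le t\le T$,
\begin{equation}\label{hold}
\|f(t)\|_{C^\alpha}\le\Gamma\|f(0)\|_{C^\alpha}+C_{M,T}\|F\|_{L^6(Q_T)} .
\end{equation}
\end{prop}

We first follow the evolution of a test function with mean zero.

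\begin{lemma}\label{atom}
There are $\delta>0$ depending on $\Om$, and $\alpha\in(0,\frac14]$ and $C_M$ depending on $\Om$ and $M$, such that the following holds. Let $b$ be regular, and let $g\in H^1(Q_T)$ solve $\pa_sg+b\cdot\na g+\LN g=0$. Assume that $g(0)$ has mean zero, is supported in $B(x_0,r)$ with $x_0\in\overline\Om$, and satisfies $\|g(0)\|_2\le1/r$. Put $\lambda=r+\delta s$ and $a=(r/\lambda)^\alpha$. Then there is a curve $X(s)\in\overline\Om$ such that
\[
\|g(s)\|_1+\lambda\|g(s)\|_2+\lambda^{-\frac12}\int_\Om|x-X(s)|^{\frac12}|g(x,s)|\,dx\le C_M\,a .
\]
\end{lemma}

\begin{proof}
Let $X'=b_\lambda(X,s)$ and $X(0)=x_0$, with $b_\lambda$ as in \eqref{br}. This field is Lipschitz and tangent, so $X$ stays in $\overline\Om$. Set
\[
w=(\lambda^2+|x-X|^2)^{\frac14},\qquad m=\|g\|_1,\qquad e=\|g\|_2,\qquad \mu=\int_\Om w|g| .
\]
With $B\ge1$ to be chosen, let
\[
q=\max\{q_1,q_2,q_3\},\qquad q_1=\frac{\lambda e}a,\quad q_2=\frac\mu{B\lambda^{1/2}a},\quad q_3=\frac ma .
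\]
These functions are absolutely continuous, and $q(0)\le C$. It suffices to prove that $q_i'\le0$ at almost every time at which $q_i=q>0$. The mean of $g$ is zero at all times.

\emph{Case $q_1=q$.} Then $m\le\lambda e$. By \eqref{sob}, $e^3\le m\|g\|_4^2\le Cm\,\E(g,g)$. Since $ee'=-\E(g,g)$, we get $e'\le-c_1e^2/m\le-c_1e/\lambda$. We choose $\delta=c_1/2$. Then $q_1'/q_1\le(-c_1+(1+\alpha)\delta)/\lambda\le0$.

\emph{Case $q_2=q$.} For convex $\Psi\in C^2$ with bounded second derivative, the C\'ordoba--C\'ordoba inequality (\cite{cc}) takes the form $\E(g,w\Psi'(g))\ge\E(\Psi(g),w)$. It holds already for the integrands. Letting $\Psi$ tend to the absolute value gives $\int w\sgn(g)\LN g\ge\int|g|\LN w$. Since $\pa_\lambda w\le\lambda^{-1/2}$, it follows that
\[
\mu'\le\int_\Om|g|\Big(\big(b-b_\lambda(X)\big)\cdot\na w-\LN w\Big)+\delta\lambda^{-\frac12}m .
\]
We have $|\na w|\le(\lambda^2+|x-X|^2)^{-1/4}$, so (A) gives $\|\LN w\|_6\le C\lambda^{-1/6}$. Using Lemma \ref{bmo} on dyadic annuli,
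\[
\big\|\big(b-b_\lambda(X)\big)\cdot\na w\big\|_6\le CM\sum_{k\ge0}(1+k)(2^k\lambda)^{\frac13-\frac12}\le CM\lambda^{-\frac16}.
\]
Also $\|g\|_{6/5}\le m^{2/3}e^{1/3}\le qa\lambda^{-1/3}$. Altogether,
\[
\mu'\le C_2(1+M)\,qa\lambda^{-\frac12}=\frac{C_2(1+M)}B\,\frac\mu\lambda .
\]
The logarithmic derivative of $\lambda^{1/2}a$ is at least $\delta/(4\lambda)$. We choose $B=1+4C_2(1+M)/\delta$, and obtain $q_2'\le0$.

\emph{Case $q_3=q$.} Now $\mu\le B\lambda^{1/2}m$ and $e\le m/\lambda$. The integral of $|g|$ outside the ball $\mathcal B=B(X,16B^2\lambda)$ is therefore at most $m/4$. Since $g$ has mean zero, both $g_+$ and $g_-$ have integral at least $m/4$ over $\mathcal B$. By the Cauchy--Schwarz inequality, $|\{g<0\}\cap\mathcal B|\ge\lambda^2/16$. Approximating the sign function, and using Fatou's lemma and \eqref{K}, we get
\[
m'=-\int_\Om\sgn(g)\LN g\le-\iint_{g(x)>0>g(y)}K(x,y)g(x)\,dx\,dy\le-c_3B^{-6}\frac m\lambda .
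\]
Thus $q_3'\le0$ if $\alpha=\min\{\frac14,c_3B^{-6}/\delta\}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{holder}]
Let $b$ be regular and fix $t$. Take $g_0\in C_0^\infty(\Om\cap B(x_0,r))$ with mean zero and $\|g_0\|_2\le1/r$. By Appendix 2, the equation of Lemma \ref{atom} with drift $-b(t-s)$ has a solution $g\in H^1(Q_t)$ with datum $g_0$. Differentiating $\int f(t-s)g(s)$ in $s$, we find
\[
\int_\Om f(t)g_0=\int_\Om f(0)g(t)+\int_0^t\!\!\int_\Om F(t-s)g(s)\,dx\,ds .
\]
Because $g(t)$ has mean zero, the first term on the right is at most
\[
[f(0)]_\alpha\int_\Om|x-X|^\alpha|g|\le[f(0)]_\alpha\,\|g\|_1^{1-2\alpha}\Big(\int_\Om|x-X|^{\frac12}|g|\Big)^{2\alpha}\le C_M[f(0)]_\alpha\,r^\alpha .
\]
Next, $\|g(s)\|_{6/5}\le C_Mr^\alpha(\delta s)^{-\alpha-1/3}$, and $\frac65(\alpha+\frac13)<1$. The second term is thus at most $C_{M,T}\,r^\alpha\|F\|_{L^6(Q_T)}$. Taking the supremum over $g_0$, we bound $[f(t)]_\alpha$ by Campanato's criterion. The mean of $f$ is controlled by $\frac d{dt}\int f=\int F$. This proves \eqref{hold}.

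If $b$ is not regular, replace it by the regular drift $b^\ep=R_D^\perp J_\ep\varphi$, and replace $F$ by $F+(b^\ep-b)\cdot\na f$. We have $|J_\ep\varphi|\le M$, and $b^\ep\to b$ in $L^{12}(Q_T)$. So we may let $\ep\to0$.
\end{proof}

For $\ep>0$ we consider the approximate problem
\begin{equation}\label{reg}
\pa_t\theta+u\cdot\na\theta+\LN\theta=0,\qquad u=\na^\perp\psi,\quad\psi=S_\ep\theta,\qquad\theta(0)=\theta_0 .
\end{equation}
Appendix 2 provides a solution $\theta\in H^1(Q_T)$ with $|\theta|\le M:=\|\theta_0\|_\infty$. Its drift is regular. Proposition \ref{holder} and (A) give, uniformly in $\ep$ and $t$,
\begin{equation}\label{apriori}
\|\theta(t)\|_{C^\alpha}\le\Gamma\|\theta_0\|_{C^\alpha},\qquad\|u(t)\|_p\le C_pM\quad(p<\infty).
\end{equation}

\section{Gradient bounds}

From now on constants may also depend on $T$ and $\|\theta_0\|_{W^{1,\infty}}$. They do not depend on $h$, and they depend on $\ep$ only when written $C_\ep$. We first show that the tangential derivatives control all the others.

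\begin{lemma}\label{recover}
Let $\theta$ be the solution of \eqref{reg} above and let $2\le q<q_1<\infty$. If $Z_j\theta\in L^{q_1}(Q_T)$ for $j=0,1,2$, then $\theta\in W^{1,q}(Q_T)$ and
\[
\|\theta\|_{W^{1,q}(Q_T)}\le C\Big(1+\sum_j\|Z_j\theta\|_{L^{q_1}(Q_T)}\Big).
\]
\end{lemma}

\begin{proof}
Near the boundary, $\na\rho$ and $Z_0$ are orthonormal, and $u\cdot\na\rho=-Z_0\psi$. For small $\ell>0$ let $\zeta=-\mathbf 1_{\{d<\ell\}}(Z_0\psi)\na\rho$. We use this frame in $\{d<\ell\}$, and \eqref{span} elsewhere. Together with \eqref{normal} and \eqref{apriori}, this gives
\begin{equation}\label{split}
u\cdot\na\theta=\zeta\cdot\na\theta+G,\qquad\|\zeta\|_{L^\infty}\le C\ell^\gamma,\qquad|G|\le C_\ell\,|u|\sum_j|Z_j\theta| .
\end{equation}
Choose $\ell$ so that $\|\zeta\|_{L^\infty}\max\{C_{2,T},C_{q,T}\}\le\frac12$, with the constants of (B). By \eqref{apriori} and H\"older's inequality, $\|G\|_{L^q(Q_T)}\le C\sum_j\|Z_j\theta\|_{L^{q_1}(Q_T)}$.

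By (B) and the contraction principle, the linear problem
\[
\pa_tf+\LN f+\zeta\cdot\na f=-G,\qquad f(0)=\theta_0,
\]
has a solution in $W^{1,q}(Q_T)$ which obeys the stated bound. For the same reason it has only one solution in $H^1(Q_T)$. Hence $f=\theta$.
\end{proof}

We turn to the tangential derivatives. The flow $\Phi_h$ has Jacobian one, so $U_h(\na^\perp\psi\cdot\na\theta)=\na^\perp U_h\psi\cdot\na U_h\theta$. Therefore $f=\delta_h\theta$ solves
\begin{equation}\label{feq}
\pa_tf+u\cdot\na f+\LN f=F_h:=-\na^\perp\delta_h\psi\cdot\na U_h\theta-\frac1h[U_h,\LN]\theta .
\end{equation}
By Lemmas \ref{comm} and \ref{stream}, for $q\ge1$ and $0<|h|\le h_0$,
\begin{equation}\label{Fh}
\|F_h\|_{L^q(Q_T)}\le C\big(1+\|\theta\|_{W^{1,2q}(Q_T)}\big)^2 .
\end{equation}

\begin{prop}\label{grad}
For every $q<\infty$, the solutions of \eqref{reg} are bounded in $W^{1,q}(Q_T)$, uniformly in $\ep$.
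\end{prop}

\begin{proof}
Let $p\ge2$, and put $p_*=p+\frac1{1-\alpha}>p+1$. The function $f=\delta_h\theta$ lies in $H^1(Q_T)\cap L^\infty$, so we may multiply \eqref{feq} by $|f|^{p-2}f$ and integrate. The transport term vanishes. We apply \eqref{low2} with $\vartheta=h^{-1}\int_0^hU_\sigma\theta\,d\sigma$, which is bounded in $C^\alpha$ by \eqref{apriori}. Since $\|f(0)\|_p\le C\|\na\theta_0\|_\infty$, the result is
\begin{equation}\label{energy}
\int_{Q_T}|\delta_h\theta|^{p_*}\le C+C\int_{Q_T}|F_h|\,|\delta_h\theta|^{p-1}.
\end{equation}

We first check that all norms are finite. Suppose $\theta\in W^{1,p}(Q_T)$; this is known for $p=2$. Since $\|\psi(t)\|_{C^2}\le C_\ep$, we have $|\na\delta_h\psi|\le C_\ep$. By Lemma \ref{comm}, $F_h$ is then bounded in $L^p(Q_T)$ uniformly in $h$, and so is $\delta_h\theta$. Letting $h\to0$ in \eqref{energy} gives $Z_j\theta\in L^{p_*}(Q_T)$. Lemma \ref{recover} yields $\theta\in W^{1,p+1}(Q_T)$. By induction, $\theta\in W^{1,q}(Q_T)$ for all $q$.

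Now let $Y=1+\|\theta\|_{W^{1,p+1}(Q_T)}$. By \eqref{Fh} with $q=\frac{p+1}2$ and H\"older's inequality, the right side of \eqref{energy} is at most $CY^{p+1}$. Letting $h\to0$ and using Lemma \ref{recover} once more,
\[
Y^{p_*}\le C\Big(1+\sum_j\|Z_j\theta\|_{L^{p_*}(Q_T)}\Big)^{p_*}\le CY^{p+1}.
\]
Since $p_*>p+1$, this bounds $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Denote the solutions of \eqref{reg} by $\theta^\ep$. By Proposition \ref{grad}, a subsequence converges to a function $\theta$, uniformly in $\overline{Q_T}$ and weakly in every $W^{1,q}(Q_T)$. By (A), the velocities converge strongly to $R_D^\perp\theta$ in every $L^q(Q_T)$. Hence $\theta$ solves \eqref{sqg} and satisfies \eqref{unif}.

Let $\theta$ and $\tilde\theta$ be two solutions in $W^{1,3}(Q_T)$ with the same datum. Their difference $w=\theta-\tilde\theta$ has mean zero and solves
\[
\pa_tw+\tilde u\cdot\na w+\LN w=-R_D^\perp w\cdot\na\theta .
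\]
We have $\int w\,\tilde u\cdot\na w=0$, because $\tilde u=\na^\perp\tilde\psi$ with $\tilde\psi\in W_0^{1,3}$. By (A) and \eqref{sob},
\[
\frac12\frac d{dt}\|w\|_2^2+\E(w,w)\le C\|\na\theta\|_3\|w\|_3^2\le C\|\na\theta\|_3\|w\|_2^{\frac23}\E(w,w)^{\frac23}.
\]
Young's inequality gives $\frac d{dt}\|w\|_2^2\le C\|\na\theta\|_3^3\|w\|_2^2$, so $w=0$. In particular, the solutions constructed for different values of $T$ agree.
\end{proof}

\section{The boundary condition}

\begin{proof}[Proof of Theorem \ref{wall}]
Let $\theta$ be the solution of Theorem \ref{main}, and let $\psi=\LD^{-1}\theta$. Formulas \eqref{split}, \eqref{feq} and \eqref{Fh} remain valid for $\ep=0$.

\emph{Step 1: tangential and time derivatives.} For $f=\delta_h\theta$, the function $tf$ belongs to $W^{1,12}(Q_T)$ and vanishes at $t=0$. It solves the equation of Proposition \ref{holder} with right side $tF_h+f$. By \eqref{Fh}, this right side is bounded in $L^6(Q_T)$ uniformly in $h$.

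The same argument applies to $f=h^{-1}(\theta(\cdot+h)-\theta)$, the difference quotient in time. It satisfies
\[
\pa_tf+u\cdot\na f+\LN f=-R_D^\perp f\cdot\na\theta(\cdot+h),
\]
and the right side is bounded in $L^6(Q_T)$ by (A) and Theorem \ref{main}. Letting $h\to0$, we obtain, for almost every $t\in(0,T)$,
\begin{equation}\label{tang}
\|\pa_t\theta(t)\|_{C^\alpha}+\sum_j\|Z_j\theta(t)\|_{C^\alpha}\le\frac Ct .
\end{equation}

We now fix a time $t\in(t_0,T)$ at which \eqref{tang} and \eqref{sqg} hold and $\theta(t)\in W^{1,q}$ for all $q$. Almost every time has these properties. The bounds below are uniform over such times, and $\gamma$ denotes positive exponents which depend only on $\alpha$.

\emph{Step 2: the drift term.} By (A), \eqref{sqg} and \eqref{split},
\[
\|\na\theta\|_q\le C\big(\|\pa_t\theta\|_q+\ell^\gamma\|\na\theta\|_q+\|G\|_q\big).
\]
Taking $\ell$ small and using \eqref{tang}, we bound $\theta(t)$ in every $W^{1,q}(\Om)$. By Proposition \ref{layer},
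\begin{equation}\label{uv}
u=\tfrac2\pi\,\theta\log(1/\rho)\,Z_0+v,\qquad\|v\|_{C^\gamma}\le C .
\end{equation}
We claim that $v\cdot\na\theta$ is bounded in a H\"older space on $\overline\Om$. Away from the boundary this follows from \eqref{span} and \eqref{tang}. Near the boundary,
\[
v\cdot\na\theta=(v\cdot Z_0)Z_0\theta+\frac{ae}\rho,\qquad a=v\cdot\na\rho=-Z_0\psi,\qquad e=\rho\,\na\rho\cdot\na\theta .
\]
The first term is H\"older continuous by \eqref{tang} and \eqref{uv}. By \eqref{zpsi} with $p=4/\alpha$, the function $a$ is bounded in $C^{1-\alpha/2}$ and vanishes on $\pa\Om$. By \eqref{span} and \eqref{tang}, $e$ is bounded in $C^\alpha$. It also vanishes on $\pa\Om$, since $e/\rho$ is integrable.

Hence $|ae/\rho|\le C\rho^{\alpha/2}$, which controls the increments of $ae/\rho$ when $|x-y|\ge\rho(x)/2$. When $|x-y|<\rho(x)/2$, the increment is at most
\[
C\Big(|x-y|^{1-\frac\alpha2}\rho^{\alpha-1}+|x-y|^\alpha\rho^{-\frac\alpha2}+|x-y|\,\rho^{\frac\alpha2-1}\Big)\le C|x-y|^{\frac\alpha2},\qquad\rho=\rho(x).
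\]
This proves the claim.

\emph{Step 3: the normal derivative.} The equation now reads
\[
\LN\theta=\varphi_1+\varphi_2\log(1/\rho),\qquad\varphi_1=-\pa_t\theta-v\cdot\na\theta,\qquad\varphi_2=-\tfrac2\pi\,\theta Z_0\theta ,
\]
with $\varphi_1$ and $\varphi_2$ bounded in a H\"older space. Since $\na\theta=R_N\LN\theta$, Proposition \ref{layer} bounds $\na\theta$ in $C^\gamma$. By \eqref{traces},
\[
\na\rho\cdot\na\theta=-\tfrac\pi2\,\varphi_2=\theta Z_0\theta\qquad\text{on }\pa\Om .
\]
As $n=-\na\rho$ and $\tau=-Z_0$, this is \eqref{bc}.

So far $t$ was outside a null set. But $\theta$ is continuous in $\overline{Q_T}$, so the $C^{1,\gamma}$ bound extends to all $t\in[t_0,T]$. By interpolation, $\theta$ is continuous in $t$ with values in $C^1(\overline\Om)$, and \eqref{bc} extends to all $t>0$. The assertion about $u$ is \eqref{uv}, which holds at every time by \eqref{unif}.
\end{proof}

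\section{Example: Half Space}

The following calculation is formal and is not used in the proofs. In $\{x_2>0\}$, the operator $\LN$ acts on the even extension of $\theta$, and $\LD^{-1}$ acts on the odd extension. The first extension has a corner on the wall and the second has a jump. In one variable, up to terms that are smooth at the origin,
\[
\Lambda|x_2|=-\frac2\pi\log\frac1{|x_2|},\qquad\Lambda^{-1}\sgn x_2=\frac2\pi\,x_2\log\frac1{|x_2|}.
\]
Thus $u_1\approx-\frac2\pi\theta\log(1/x_2)$ and $\LN\theta\approx-\frac2\pi\pa_2\theta\log(1/x_2)$, and
\[
u\cdot\na\theta+\LN\theta\approx-\frac2\pi\big(\theta\,\pa_1\theta+\pa_2\theta\big)\log\frac1{x_2}.
\]
For $\pa_t\theta$ to be bounded, the bracket must vanish on the wall. Here $n=(0,-1)$ and $\tau=(1,0)$, so this is \eqref{bc}.

\section{Appendix 1}

We prove \eqref{expD} and \eqref{expN} by comparing the heat semigroups with one-dimensional profiles. Let $\|\varphi\|_{C^3}=1$ and
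\[
E(\rho,t)=\operatorname{erf}\Big(\frac\rho{2\sqrt t}\Big),\qquad E_\rho=\frac{e^{-\rho^2/4t}}{\sqrt{\pi t}},\qquad m=\rho E+2tE_\rho .
\]
Then $E_t=E_{\rho\rho}$, $m_\rho=E$ and $m_t=m_{\rho\rho}=E_\rho$. From the expansion of the exponential integral,
\begin{equation}\label{expint}
\frac1{\sqrt\pi}\int_0^1t^{-\frac12}E_\rho\,dt=\frac2\pi\log\frac1\rho+\text{a smooth function of }\rho\ge0 .
\end{equation}
In both integrals of \eqref{sub}, the range $t\ge1$ contributes a Lipschitz function to the left sides of \eqref{expD} and \eqref{expN}, by \eqref{heat}. We may therefore restrict to $t\le1$.

\emph{The Dirichlet case.} The function $V=\varphi E(\rho,t)$ vanishes on $\pa\Om$ and tends to $\varphi$ in $L^2$ as $t\to0$. It satisfies
\[
(\pa_t-\Delta)V=-E\Delta\varphi-E_\rho(2\na\rho\cdot\na\varphi+\varphi\Delta\rho)+\varphi(1-|\na\rho|^2)E_{\rho\rho}.
\]
The last term is supported away from the boundary, so the right side is $O(t^{-1/2})$ in $L^\infty$. By \eqref{heat}, $\na e^{t\Delta_D}$ has norm at most $Ct^{-3/4}$ from $L^\infty$ to $C^{1/2}$. Duhamel's formula gives
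\[
\|\na(e^{t\Delta_D}\varphi-V)\|_{C^{1/2}}\le C\int_0^t(t-s)^{-\frac34}s^{-\frac12}ds=Ct^{-\frac14},
\]
which is integrable against $t^{-1/2}dt$. It remains to integrate $\na V=E\na\varphi+\varphi E_\rho\na\rho$. By \eqref{expint}, the second term yields the logarithm in \eqref{expD}. The first yields a $C^{1/2}$ function, because the $\rho$ derivative of $\int_0^1t^{-1/2}E\,dt$ has only a logarithmic singularity.

\emph{The Neumann case.} The function $\tilde\varphi$ is bounded in $C^2$ and has zero normal derivative. Hence $V=\tilde\varphi\,m(\rho,t)$ satisfies the Neumann condition for $t>0$, and it tends to $\rho\tilde\varphi$ as $t\to0$. Now
\[
(\pa_t-\Delta)V=-m\Delta\tilde\varphi-E(2\na\rho\cdot\na\tilde\varphi+\tilde\varphi\Delta\rho)+\tilde\varphi(1-|\na\rho|^2)E_\rho
\]
is bounded. By Duhamel's formula, $W=e^{t\Delta_N}(\rho\tilde\varphi)-V$ obeys $\|W\|_\infty\le Ct$ and $\|\na W\|_\infty\le Ct^{1/2}$. So $\|W\|_{C^{1/2}}\le Ct^{3/4}$, which is integrable against $t^{-3/2}dt$. For $\rho>0$, an integration by parts in $t$ gives
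\[
\frac1{2\sqrt\pi}\int_0^1t^{-\frac32}(\rho-m)\,dt=\frac{m(\rho,1)-\rho}{\sqrt\pi}-\frac1{\sqrt\pi}\int_0^1t^{-\frac12}E_\rho\,dt .
\]
By \eqref{expint}, $\LN(\rho\tilde\varphi)+\frac2\pi\tilde\varphi\log(1/\rho)$ is bounded in $C^{1/2}$. So is $(\tilde\varphi-\varphi)\log(1/\rho)$, and \eqref{expN} follows.

\section{Appendix 2}

We construct the solutions used in Section 6. Let $b\in L^\infty(0,T;C^1(\overline\Om))$ be divergence-free and tangent, and let $f_0\in H^1(\Om)$. Denote by $P_k$ the projection onto the first $k$ Neumann eigenfunctions, and solve
\[
\pa_tf_k+P_k(b\cdot\na f_k)+\LN f_k=0,\qquad f_k(0)=P_kf_0 .
\]
The $L^2$ norm of $f_k$ does not increase. We multiply by $-\Delta f_k$ and integrate, using $\pa_nf_k=0$ and $b\cdot n=0$:
\[
\frac12\frac d{dt}\|\na f_k\|_2^2+\|\LN^{3/2}f_k\|_2^2=-\int_\Om\pa_ib_j\,\pa_jf_k\,\pa_if_k\le\|\na b\|_\infty\|\na f_k\|_2^2 .
\]
Thus $f_k$ is bounded in $L^\infty(0,T;H^1)$, and $\pa_tf_k$ is bounded in $L^\infty(0,T;L^2)$. A subsequence converges in $C([0,T];L^2)$ to a solution $f\in H^1(Q_T)$ of $\pa_tf+b\cdot\na f+\LN f=0$.

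The same argument solves \eqref{reg}. We take $b=\na^\perp S_\ep f_k$ in the Galerkin system, and use $\|\na^\perp S_\ep f\|_{C^1}\le C_\ep\|f\|_2$. Finally, let $M=\|\theta_0\|_\infty$ and multiply \eqref{reg} by $(\theta-M)_+$. The transport term vanishes and $\E(\theta,(\theta-M)_+)\ge0$, so $\theta\le M$. Likewise $\theta\ge-M$.

\end{document}
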